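\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}

\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\Zs}{\mathcal{Z}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Hom}{\operatorname{Hom}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Amenable actions twisted by line bundles]{$\mathcal Z$-stability for $\mathrm C^*$-algebras of line-bundle-twisted actions of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

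\begin{document}

\begin{abstract}
We show that every twist by line bundles of a free minimal action of an infinite, finitely generated amenable group with the small boundary property has a $\Zs$-stable, and hence classifiable, $\mathrm C^*$-algebra. For the integers this is a theorem of Forough, Jeong and Strung. Finite generation cannot be omitted: among countably infinite abelian groups, the statement holds precisely for the finitely generated ones. For instance, $\mathbb Q$ has a free, minimal, uniquely ergodic action with a twisted crossed product of infinite radius of comparison.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Simple, separable, unital, nuclear $\mathrm C^*$-algebras satisfying the Universal Coefficient Theorem (UCT) are classified by the Elliott invariant as soon as they absorb the Jiang--Su algebra $\Zs$; see \cite{CGSTW} and the references there. For algebras built from free minimal actions of amenable groups, $\Zs$-stability is the only one of these hypotheses that can fail. One therefore looks for dynamical conditions which guarantee it.

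Elliott and Niu proved that the crossed product by a minimal homeomorphism with the \emph{small boundary property} is $\Zs$-stable \cite{EN}, and the converse appears in the recent preprint \cite{OpenAI}. The small boundary property is also sufficient for free minimal actions of $\mathbb Z^d$ \cite{Niu} and of groups of polynomial growth \cite{Nar}. For arbitrary amenable groups, Glasner and Liu \cite{GL}, building on \cite{Kerr,KS}, obtain $\Zs$-stability from the stronger topological small boundary property. See \cite{ET} for ample groupoids.

All of these results concern untwisted algebras. A minimal homeomorphism $\alpha$ of an infinite compact metric space $X$ can also be twisted by a line bundle $\V$, giving a Cuntz--Pimsner algebra $\mathcal O_{C(X)}(\Gamma(\V,\alpha))$. This algebra is $\Zs$-stable when $X$ is finite dimensional \cite{AAF}, and the main theorem of Forough, Jeong and Strung \cite{FJS} is that the small boundary property is enough. Their proof uses orbit-breaking subalgebras, which depend on the order structure of $\mathbb Z$.

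In this paper we ask for which groups their theorem holds. A twist for an action of $G$ is a multiplicative family $\V=(\V_g)_{g\in G}$ of line bundles, and we write $C(X)\rtimes_\V G$ for the resulting $\mathrm C^*$-algebra. Our main theorem has that of \cite{FJS} as the case $G=\mathbb Z$.

\begin{theoremA}
Let $G$ be an infinite, finitely generated amenable group acting freely and minimally on a compact metric space $X$ with the small boundary property. Then $C(X)\rtimes_\V G$ is $\Zs$-stable for every twist $\V$.
\end{theoremA}

More generally, $G$ may be any countable amenable group, provided that some infinite, finitely generated subgroup has the small boundary property (Theorem~\ref{thm:main}). In the untwisted case no such finiteness condition is expected to be needed \cite[Section~9]{KS}. For twisted actions it is needed, and for abelian groups it is exactly the right condition.

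\begin{theoremB}
For a countably infinite abelian group $G$, the following are equivalent.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $G$ is finitely generated.
\item $C(X)\rtimes_\V G$ is $\Zs$-stable for every free minimal action with the small boundary property and every twist $\V$.
\item $C(X)\rtimes_\V G$ has finite radius of comparison for every free, minimal, uniquely ergodic action and every twist $\V$.
\end{enumerate}
Statements \textup{(2)} and \textup{(3)} also fail for every countably infinite locally finite group.
\end{theoremB}

We do not decide whether (2) fails for every infinitely generated amenable group, and we do not address the converse of Theorem~A.

The untwisted crossed products of our counterexamples are $\Zs$-stable, so regularity of a twisted algebra cannot be read off from that of the untwisted one. The difficulty is that an open set need not be Cuntz equivalent to its translate by $g$, and the loss grows with the complexity of $\V_g$. We therefore move open sets one generator at a time, along a continuous flow on the Cayley graph. Moving any number of copies of a set across one edge costs only a bounded number of additional copies. The flow is chosen without cycles and with paths of bounded length, so that this cost is paid only boundedly often on each edge. By the small boundary property, most edges lie in towers over which the twist is trivial, and there nothing is paid. The rounding of real flows to obtain equidecompositions goes back to Marks and Unger \cite{MU} in the Borel setting. The final passage from comparison to $\Zs$-stability follows the strategy of \cite{CJKMST,Kerr}.

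For locally finite groups, our counterexamples are variants of Villadsen's algebras \cite{Vil}; for groupoid models of such algebras see \cite{LR}. For a group such as $\mathbb Q$, the obstruction has to survive a free action of an infinite cyclic subgroup. We arrange this with a Borsuk--Ulam theorem deduced from the Segal conjecture, in the manner of Bartsch \cite{Bar}. Borsuk--Ulam obstructions for aperiodic homeomorphisms were used earlier in \cite{TTY}.

The paper is organized as follows. Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:alg} introduces the algebras and estimates the cost of a single move. The flows are constructed in Section~\ref{sec:flow} and are used to compare open sets in Section~\ref{sec:comp}. Theorem~A is proved in Section~\ref{sec:Z}, and Theorem~B in Section~\ref{sec:inf}.

\section{\texorpdfstring{$\mathrm C^*$}{C*}-algebraic and dynamical preliminaries}\label{sec:prelim}

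\subsection{Cuntz comparison}
For positive matrices $a,b$ over a $\mathrm C^*$-algebra $A$, write $a\precsim b$ if $x_k^*bx_k\to a$ for some matrices $x_k$. The equivalence classes $[a]$ form the ordered monoid $W(A)$. We use the standard facts that $[x^*x]=[xx^*]$, that $\|a-b\|<\epsilon$ implies $(a-\epsilon)_+\precsim b$, and that $a\precsim b$ whenever $a$ is a limit of elements $a_k\precsim b$.

Let $A$ be simple, unital and nuclear, with a tracial state. Its \emph{radius of comparison} \cite{Toms} is the infimum of those $r>0$ such that $a\precsim b$ whenever $d_\tau(a)+r<d_\tau(b)$ for all tracial states $\tau$. Here $d_\tau(a)=\lim_k\tau(a^{1/k})$. The radius of comparison is zero if $A$ is $\Zs$-stable \cite{Ror}.

\begin{theorem}[{\cite[Theorem 4.1]{HO}}]\label{thm:HO}
Let $A\neq\mathbb C$ be simple, separable, unital and nuclear. Suppose that for every finite $\mathcal F\subset A$, $\epsilon>0$, $n\geq1$ and non-zero $a\in A_+$ there is a completely positive contractive \textup{(}c.p.c.\textup{)} order zero map $\varphi:M_n\to A$ such that $1-\varphi(1)\precsim a$ and $\|\xi\varphi(x)-\varphi(x)\xi\|<\epsilon$ for all $\xi\in\mathcal F$ and all contractions $x\in M_n$. Then $A$ is $\Zs$-stable.
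\end{theorem}

\subsection{The small boundary property and castles}
Throughout, $G$ is a countable amenable group with identity $e$, acting on a compact metric space $X$. We write $g\cdot f=f\circ g^{-1}$ for functions on $X$, and $M_G(X)$ for the compact set of invariant probability measures. For a Borel set $C$ put $\capa(C)=\sup_{\mu\in M_G(X)}\mu(C)$. Compactness and the portmanteau theorem give
\begin{equation}\label{eq:cap}
\capa(C_k)\to\capa\Big(\bigcap_k C_k\Big)\quad\text{for closed sets } C_1\supset C_2\supset\cdots.
\end{equation}
The action has the \emph{small boundary property} (SBP) if the open sets $V$ with $\capa(\partial V)=0$ form a basis. The SBP passes from a subgroup to any larger group. Uniquely ergodic actions have the SBP, since all but countably many spheres about a given point are null.

A \emph{castle} is a finite family $(T_i,V_i)_i$ of finite \emph{shapes} $T_i\subset G$ containing $e$ and open \emph{bases} $V_i\subset X$ such that the \emph{levels} $tV_i$, for all $i$ and $t\in T_i$, are pairwise disjoint. Its \emph{remainder} is $X\setminus\bigcup_iT_iV_i$. For finite $K,T\subset G$ let $T^K=\{t\in T\mid Kt\subset T\}$.

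\begin{theorem}[{\cite[Theorem 3.13]{KS}}]\label{thm:KS}
Suppose that $G$ is infinite and the action is free with the SBP. For every finite $K\subset G$ and $\delta>0$ there is a castle with $|T_i^K|\geq(1-\delta)|T_i|$ for all $i$, with levels of diameter less than $\delta$, and with remainder of capacity less than $\delta$.
\end{theorem}

\begin{lemma}\label{lem:subdiv}
Let $(T_i,V_i)_i$ be a castle with remainder of capacity less than $\delta$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item There are compact sets $C_i\subset V_i$ with $\capa(X\setminus\bigcup_iT_i\inte C_i)<\delta$.
\item Suppose that the action has the SBP, and let $\mathcal W$ be an open cover of $X$. Then each base can be replaced by finitely many disjoint open subsets, each with closure in a member of $\mathcal W$ and with the same shape, so that the remainder still has capacity less than $\delta$.
\end{enumerate}
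\end{lemma}

\begin{proof}
For (1), exhaust the bases by interiors of compact subsets and use \eqref{eq:cap}. For (2), cover $C_i$ by open sets $O_1,\dots,O_r\subset V_i$ with $\capa(\partial O_k)=0$ and with closures in members of $\mathcal W$. The sets $O_k\setminus\bigcup_{l<k}\overline{O_l}$ are disjoint and cover $C_i$ up to a set of capacity zero.
\end{proof}

\section{\texorpdfstring{$\mathrm C^*$}{C*}-algebras associated to actions twisted by line bundles}\label{sec:alg}

\begin{definition}
A \emph{twist} is a family $\V=(\V_g)_{g\in G}$ of Hermitian line bundles over $X$ together with an associative multiplication given by unitaries
\[
\V_g(hx)\otimes\V_h(x)\to\V_{gh}(x)
\]
depending continuously on $x$, in which $\V_e=X\times\mathbb C$ acts by scalars.
\end{definition}

In other words, $\V$ is a Fell line bundle over the transformation groupoid. Let $\E_g$ be the space of continuous sections of $\V_g$. For $\xi,\xi'\in\E_g$ and $\eta\in\E_h$, the formulas
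\[
(\xi\eta)(x)=\xi(hx)\eta(x),\qquad(\xi^*\xi')(x)=\langle\xi(x),\xi'(x)\rangle
\]
make $(\E_g)_{g\in G}$ a Fell bundle with unit fibre $C(X)$. We have $\xi f=(g\cdot f)\xi$ for $f\in C(X)$, and $\xi\xi^*=g\cdot(\xi^*\xi)$. Denote the cross-sectional $\mathrm C^*$-algebra by
\[
A=C(X)\rtimes_\V G.
\]
Since $G$ is amenable, the full and reduced completions agree, $A$ is nuclear, and the canonical expectation $\mathbb E:A\to C(X)$ is faithful \cite{Exel}. Moreover, $A$ satisfies the UCT \cite{BL}. If $G=\mathbb Z$ acts by the powers of $\alpha$, then every line bundle occurs as $\V_1$ for some twist, and $A\cong\mathcal O_{C(X)}(\Gamma(\V_1,\alpha))$ \cite{AEE}.

The following lemma is standard.

\begin{lemma}\label{lem:diag}
If the action is free, then for every non-zero $a\in A_+$ there is a non-zero $f\in C(X)_+$ with $f\precsim a$. If the action is also minimal, then $A$ is simple.
\end{lemma}

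\begin{proof}
Assume that $\|\mathbb E(a)\|=\mathbb E(a)(x)=1$, and take a finite sum $\sum_g\xi_g$, with $\xi_g\in\E_g$, at distance less than $1/4$ from $a$. By freeness there is $h\in C(X,[0,1])$ with $h(x)=1$ and $h\xi_gh=0$ for $g\neq e$. Then $\|hah-h^2\mathbb E(a)\|<1/2$, so we can take $f=(h^2\mathbb E(a)-1/2)_+$. In particular, every non-zero ideal meets $C(X)$ in a non-zero invariant ideal, which gives the second statement.
\end{proof}

Let $L(X)$ be the set of bounded lower semicontinuous functions $h:X\to\mathbb Z_{\geq0}$. If $h\leq n$, choose $a_j\in C(X)_+$ with $\{a_j>0\}=\{h\geq j\}$ and put
\[
[h]=[\diag(a_1,\dots,a_n)]\in W(A).
\]
This does not depend on the choices. For an open set $U$ we write $[U]=[1_U]$. The point of part (2) below is that the error does not depend on the size of $h$.

\begin{lemma}\label{lem:move}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
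\item The map $h\mapsto[h]$ from $L(X)$ to $W(A)$ is order preserving and additive.
\item Suppose that $\xi_0,\dots,\xi_d\in\E_g$ have no common zero in $\{h>0\}$. Then
\[
[h]\leq\big[g\cdot(h+d\,1_{\{h>0\}})\big],
\]
with equality if $d=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
First observe that if $a,b\in M_n(C(X))_+$ and the range of $a(y)$ lies in that of $b(y)$ for every $y$, then $a\precsim b$. Indeed, we may assume $\|b\|\leq1$, and then $ab^{1/k}a\to a^2$ uniformly by Dini's theorem.

(1) The observation shows that the map is order preserving. Let $p,q\in C(X)_+$ have open supports $U,V$, and let
\[
x=\begin{bmatrix}p&-pq^2\\ q&p^2q\end{bmatrix}.
\]
Then $x^*x=\diag(p^2+q^2,\,p^2q^2(p^2+q^2))$, while $xx^*$ has the same range as $\diag(p,q)$ at every point. Hence $[U]+[V]=[U\cup V]+[U\cap V]$. With $V_j=\{h\geq j\}$, this gives
\[
[V_j]+[V_{j-1}\cap U]=[\{h+1_U\geq j\}]+[V_j\cap U].
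\]
Applying this for $j=1,2,\dots$ in turn yields $[h]+[U]=[h+1_U]$. Every element of $L(X)$ is a finite sum of indicator functions of open sets, so additivity follows.

(2) Let $a=\diag(a_1,\dots,a_n)$ represent $[h]$ as above. Let $x$ be the $(n+d)\times n$ matrix over $\E_g$ with entries $x_{ij}=\xi_{i-j}a_j$, where $\xi_k=0$ for $k\notin\{0,\dots,d\}$. Identifying $\V_g(y)$ with $\mathbb C$ gives a scalar matrix $x(y)$ with
\[
(x^*x)(y)=x(y)^*x(y),\qquad(xx^*)(gy)=x(y)x(y)^*.
\]
Read vectors as the coefficients of polynomials in $z$. Then $x(y)$ is $a(y)$ followed by multiplication by $\sum_k\xi_k(y)z^k$. If $h(y)>0$, this polynomial is non-zero and has degree at most $d$. So $x(y)$ has the same kernel as $a(y)$, and its range lies in the span of the first $h(y)+d$ basis vectors. If $h(y)=0$, then $x(y)=0$. By the observation,
\[
[h]=[x^*x]=[xx^*]\leq[g\cdot(h+d\,1_{\{h>0\}})].
\]
For $d=0$, the matrix $xx^*$ is a diagonal representative of $[g\cdot h]$.
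\end{proof}

We call a castle \emph{trivializing} if $\V_t$ is trivial over $\overline{V_i}$ for all $i$ and $t\in T_i$. In that case there are contractions $v_{i,t}\in\E_t$ with $v_{i,t}^*v_{i,t}=1$ on $\overline{V_i}$. By Lemma~\ref{lem:subdiv}(2), the castle in Theorem~\ref{thm:KS} can always be taken to be trivializing.

\section{Acyclic flows}\label{sec:flow}

In the next proposition, $j_s(x)$ should be thought of as an amount of mass sent from $x$ to $sx$ at time $u(x)$. Neither freeness nor minimality is assumed.

\begin{proposition}\label{prop:flow}
Suppose that $G$ is generated by a finite symmetric set $S\ni e$. Let $f\in C(X,\mathbb R)$ satisfy $\mu(f)<0$ for all $\mu\in M_G(X)$. Then there are $j_s\in C(X)_+$, $s\in S$, and $u\in C(X,\mathbb R)$ such that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\sum_{s\in S}(j_s-s\cdot j_s)\geq f$, and
\item $u(sx)\geq u(x)+3$ whenever $j_s(x)>0$.
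\end{enumerate}
\end{proposition}

\begin{proof}
We first find a flow which may have cycles. The subspace of $C(X,\mathbb R)$ consisting of the functions $\sum_s(b_s-s\cdot b_s)$ meets the open convex set $\{b\mid b>f\}$. Otherwise the Hahn--Banach theorem would give a functional vanishing on the first set and positive on the second, and a multiple of it would be a measure $\mu\in M_G(X)$ with $\mu(f)\geq0$. Take $b_s$ accordingly and put $\psi_s(x)=b_s(x)-b_{s^{-1}}(sx)$. For some $\eta>0$ we have
\begin{equation}\label{eq:psi}
\psi_{s^{-1}}(sx)=-\psi_s(x),\qquad\sum_s\psi_s\geq f+3\eta.
\end{equation}
Fix $B>\max_s\|\psi_s\|$.

Next we choose a F\o lner set by an extremal condition, in the spirit of \cite{Pet}. For $P,P'\subset G$, let $E(P,P')=E(P',P)$ be the number of pairs $(g,s)\in P\times S$ with $sg\in P'$. By amenability there is a non-empty finite set $F$ with $B\,E(F,G\setminus F)\leq\eta|F|$. Take one of least cardinality, and translate it on the right so that $e\in F$. If $\emptyset\neq P\subset F$, then $F'=F\setminus P$ satisfies $B\,E(F',G\setminus F')\geq\eta|F'|$. Subtracting, we get
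\begin{equation}\label{eq:iso}
B\,E(P,G\setminus F)-B\,E(P,F\setminus P)\leq\eta|P|.
\end{equation}

Let $\Phi_{s,x}(r)$ be the point of $[\psi_s(x)-B,\psi_s(x)+B]$ nearest to $r\in\mathbb R$. For $v\in C(X,\mathbb R)$ define
\[
J_sv(x)=\Phi_{s,x}(v(x)-v(sx)).
\]
This function is continuous, and $J_{s^{-1}}v(sx)=-J_sv(x)$. The map $(r,r')\mapsto r-\Phi_{s,x}(r-r')$ is non-decreasing in each variable, and commutes with adding the same constant to both. Hence $v\mapsto v-J_sv$ is $1$-Lipschitz in the supremum norm. With $\kappa=\eta/(2B|F|)$, the map
\[
v\mapsto(|S|+\kappa)^{-1}\Big(f+2\eta+\sum_s(v-J_sv)\Big)
\]
is therefore a strict contraction of $C(X,\mathbb R)$. Its fixed point $v$ satisfies
\begin{equation}\label{eq:fix}
\sum_sJ_sv=f+2\eta-\kappa v.
\end{equation}

We claim that $v\leq2B|F|$. Suppose that $v(x)>2B|F|$. Then one of the $|F|$ intervals $(2Bk,2B(k+1))$, $0\leq k<|F|$, contains none of the values $v(gx)$, $g\in F$. For such a $k$ let
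\[
P=\{g\in F\mid v(gx)\geq2B(k+1)\},\qquad
\Sigma=\sum_{(g,s)\in P\times S}\big(J_sv(gx)-\psi_s(gx)\big).
\]
Note that $e\in P$. The terms of $\Sigma$ with $sg\in P$ sum to zero by antisymmetry. Those with $sg\in F\setminus P$ equal $B$, because there $v(gx)-v(sgx)\geq2B$. The remaining terms are at least $-B$. So $\Sigma\geq-\eta|P|$ by \eqref{eq:iso}. On the other hand, $v(gx)>0$ for $g\in P$, so \eqref{eq:psi} and \eqref{eq:fix} give $\Sigma<-\eta|P|$. This contradiction proves the claim. Thus $\kappa v\leq\eta$, and $\sum_sJ_sv\geq f+\eta$.

Finally, let $\delta=\eta/|S|$, $j_s=(J_sv-\delta)_+$ and $u=-3v/\delta$. Since $S$ is symmetric,
\[
\sum_s(j_s-s\cdot j_s)=\sum_s\big((J_sv-\delta)_+-(-J_sv-\delta)_+\big)\geq\sum_s(J_sv-\delta)\geq f.
\]
The interval defining $\Phi_{s,x}$ contains $0$. Hence $j_s(x)>0$ implies $v(x)-v(sx)>\delta$, which gives (2).
\end{proof}

\section{Comparison of open sets}\label{sec:comp}

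We now turn the real-valued flows into Cuntz subequivalences. For $r\geq0$, put $r^\sharp=\lceil r\rceil$ and $r^\flat=\max\{\lceil r\rceil-1,0\}$. Both are non-decreasing and lower semicontinuous in $r$, so $b^\sharp,b^\flat\in L(X)$ for $b\in C(X)_+$. We have $r^\flat\geq r-1$ and
\begin{equation}\label{eq:round}
\begin{gathered}
(r+r')^\sharp\leq r^\sharp+r'^\sharp\leq(r+r')^\sharp+1,\\
r^\flat+r'^\flat\leq(r+r')^\flat,\qquad r^\sharp+r'^\flat\leq(r+r')^\sharp.
\end{gathered}
\end{equation}

Suppose that we are given the following data:
\begin{enumerate}[label=(\alph*)]
\item a finite symmetric set $S\ni e$, and $d\geq0$ such that each $\V_s$, $s\in S$, has $d+1$ sections without a common zero;
\item a trivializing castle $(T_i,V_i)_i$ and compact sets $C_i\subset V_i$, for which we put $\Omega=\bigcup_iT_i^S\inte C_i$;
\item functions $\theta,\Theta\in C(X,[0,1])$ with $\theta=1$ on $X\setminus\Omega$ and $\Theta=1$ on $S\{\theta>0\}$.
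\end{enumerate}
Choose $\chi_i\in C(X,[0,1])$ supported in $V_i$ and equal to $1$ on $C_i$, and let $\chi=\sum_i\sum_{t\in T_i}t\cdot\chi_i$. Note that $\Theta=1$ wherever $\chi\neq1$. To avoid rounding errors inside the towers, we collect the mass of each tower in its base before rounding. This is done by the positive linear map
\[
\Pi:C(X)\to C(X),\qquad\Pi b=(1-\chi)b+\sum_i\sum_{t\in T_i}\chi_i\,(t^{-1}\cdot b).
\]

\begin{lemma}\label{lem:step}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For $b\in C(X)_+$ we have
\[
[(\Pi b)^\sharp]\leq[(\chi b)^\sharp+((1-\chi)b)^\sharp],\qquad
[(\chi b)^\flat+((1-\chi)b)^\flat]\leq[(\Pi b)^\flat].
\]
\item Let $s\in S$ and $m,a,\rho\in C(X)_+$, with $\rho=1$ on $\{s\cdot a>0\}$. Then
\[
\big[(\Pi(m+a))^\sharp\big]\leq\big[(\Pi(m+s\cdot a+(d+4)\Theta\rho))^\sharp\big].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $b_{i,t}=\chi_i\,(t^{-1}\cdot b)$. The functions $t\cdot b_{i,t}$ have disjoint supports and sum to $\chi b$. Since the castle is trivializing, Lemma~\ref{lem:move} gives
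\[
\sum_{i,t}[b_{i,t}^\sharp]=[(\chi b)^\sharp],\qquad\sum_{i,t}[b_{i,t}^\flat]=[(\chi b)^\flat].
\]
Now apply \eqref{eq:round}.

(2) Let $a'=(1-\theta)a$ and $a''=\theta a$. We first check that $\Pi(s\cdot a')=\Pi a'$. As $a'$ vanishes off $\Omega$, both $a'$ and $s\cdot a'$ vanish where $\chi\neq1$. For $x\in V_i$ and $t\in T_i$, disjointness of the levels shows that $s^{-1}tx\in\Omega$ is possible only if $t\in sT_i^S$. Therefore
\[
\sum_{t\in T_i}a'(s^{-1}tx)=\sum_{t\in T_i^S}a'(tx)=\sum_{t\in T_i}a'(tx),
\]
as required.

Let $I=1_{\{a''>0\}}$ and $h=s\cdot((a'')^\sharp+(d+1)I)$. By (1), \eqref{eq:round} and Lemma~\ref{lem:move}(2),
\[
[(\Pi a'')^\sharp]\leq[(a'')^\sharp+I]\leq[h].
\]
Put $b=s\cdot a''+(d+4)\Theta\rho$. On $\{h>0\}$ we have $\Theta\rho=1$, and hence
\[
h\leq s\cdot a''+d+2=b-2\leq(\chi b)^\flat+((1-\chi)b)^\flat.
\]
So $[h]\leq[(\Pi b)^\flat]$ by (1). Using \eqref{eq:round} twice more, we obtain
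\begin{align*}
[(\Pi(m+a))^\sharp]&\leq[(\Pi(m+a'))^\sharp]+[(\Pi a'')^\sharp]\\
&\leq[(\Pi(m+s\cdot a'))^\sharp]+[(\Pi b)^\flat]\leq[(\Pi(m+s\cdot a'+b))^\sharp].\qedhere
\end{align*}
\end{proof}

\begin{theorem}\label{thm:comp}
Let $G$ act freely on $X$, and suppose that some infinite, finitely generated subgroup of $G$ acts with the SBP. Let $\V$ be a twist. If $O,U\subset X$ are open and $\mu(O)<\mu(U)$ for all $\mu\in M_G(X)$, then $[O]\leq[U]$ in $W(C(X)\rtimes_\V G)$.
\end{theorem}

\begin{proof}
It is enough to show that $[O']\leq[U]$ for every open set $O'$ with closure in $O$. Take a continuous function $c_0$ with $1_{O'}\leq c_0\leq1_O$. By compactness of $M_G(X)$, there are a continuous function $w$ with $0\leq w\leq1_U$ and a multiple $c$ of $c_0$ such that $c>1$ on $O'$ and $\mu(c)<\mu(w)$ for all $\mu\in M_G(X)$.

Write $G$ as an increasing union of finitely generated groups $G_k$ containing the given subgroup. The compact sets $\{\mu\in M_{G_k}(X)\mid\mu(c)\geq\mu(w)\}$ decrease to the empty set. So for some $H=G_k$ and some $\gamma>0$ we have $\mu(w-c)\geq\gamma$ on $M_H(X)$. The action of $H$ has the SBP. In the rest of the proof, castles, measures and capacities refer to $H$.

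Let $S\ni e$ be a finite symmetric generating set of $H$. As $S$ is finite and $X$ is compact, there is $d$ as in (a). Put $L=3|S|(d+4)$ and choose $\delta>0$ with
\[
2\delta|S|(L+3)<\gamma.
\]
Theorem~\ref{thm:KS} and Lemma~\ref{lem:subdiv} give data as in (b) with $|T_i^S|\geq(1-\delta)|T_i|$ and $\capa(X\setminus\bigcup_iT_i\inte C_i)<\delta$. The levels of one tower have equal measure, so $\capa(X\setminus\Omega)<2\delta$. By \eqref{eq:cap} there is $\theta'\in C(X,[0,1])$ equal to $1$ on a neighbourhood of $X\setminus\Omega$, with $\mu(\theta')<2\delta$ for all $\mu$. Choose $\theta$ as in (c) supported in that neighbourhood, and let $\Theta=\max_{s\in S}s\cdot\theta'$. Then (c) holds and $\mu(\Theta)<2\delta|S|$. Set
\[
c'=c+2\Theta,\qquad w'=(1-\Theta)w,\qquad f=c'+L\Theta-w'.
\]
Since $f\leq c-w+(L+3)\Theta$, we have $\mu(f)<0$ for all $\mu\in M_H(X)$.

Let $j_s$ and $u$ be given by Proposition~\ref{prop:flow}. Adding a constant to $u$, we may assume that $1\leq u\leq p$ for an integer $p$. For $1\leq k\leq p$ and $s\in S$ define
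\begin{align*}
a_{k,s}&=(1-|u-k|)_+\,j_s,\\
\rho_{k,s}&=\min\big\{1,\ (3-2|s\cdot u-k|)_+,\ (u-k-1)_+\big\},\\
b_{k,s}&=s\cdot a_{k,s}+(d+4)\Theta\rho_{k,s}.
\end{align*}
If $a_{k,s}(x)>0$, then $|u(x)-k|<1$ and $u(sx)>k+2$, so that $\rho_{k,s}(sx)=1$. We also see that
\begin{equation}\label{eq:supp}
a_{k,s}=0\ \text{ on }\{u\geq k+1\},\qquad b_{k,s}=0\ \text{ on }\{u\leq k+1\}.
\end{equation}
Since $\sum_ka_{k,s}=j_s$ and $\sum_k\rho_{k,s}\leq3$, we have $\sum_{k,s}(a_{k,s}-b_{k,s})\geq f-L\Theta=c'-w'$.

List the pairs $(k,s)$ in order of non-decreasing $k$, and relabel the functions accordingly as $a_1,\dots,a_r$ and $b_1,\dots,b_r$. For $0\leq l\leq r$ put
\[
m_l=w'+\sum_{n>l}(a_n-b_n).
\]
Thus $m_0\geq c'$ and $m_r=w'$. We claim that for $1\leq l\leq r$ the function
\[
m:=m_{l-1}-a_l=m_l-b_l
\]
is non-negative. Let $(k,s)$ be the $l$th pair, and use \eqref{eq:supp}. Where $u\leq k+1$ we have $b_n=0$ for all $n\geq l$, so $m\geq w'$. Where $u\geq k+1$ we have $a_n=0$ for all $n\leq l$, so $m\geq m_0$. This proves the claim.

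Lemma~\ref{lem:step}(2) now gives $[(\Pi m_{l-1})^\sharp]\leq[(\Pi m_l)^\sharp]$ for each $l$. Consequently
\[
[(\Pi c')^\flat]\leq[(\Pi m_0)^\sharp]\leq[(\Pi w')^\sharp].
\]
At each point of $O'$, either $\chi=1$ and $c'>1$, or else $\Theta=1$ and $c'>3$. In both cases $(\chi c')^\flat+((1-\chi)c')^\flat\geq1$. Also, $w'$ vanishes where $\chi\neq1$, so $(\chi w')^\sharp+((1-\chi)w')^\sharp\leq1_U$. By Lemma~\ref{lem:step}(1), we conclude that $[O']\leq[U]$.
\end{proof}

\section{\texorpdfstring{$\mathcal Z$}{Z}-stability}\label{sec:Z}

In this section $G$ is infinite, the action is free and minimal with the SBP, and $A=C(X)\rtimes_\V G$. For an open set $V$ let $A_V$ be the hereditary subalgebra generated by $C_0(V)$.

Let $(T_i,V_i)_i$ be a trivializing castle with sections $v_{i,t}$. For $f\in C_0(V_i)$ and $f'\in C_0(V_{i'})$, the product $fv_{i,t}^*v_{i',t'}f'$ equals $ff'$ if $(i,t)=(i',t')$. Otherwise it is zero, because the levels are disjoint. Hence there are $^*$-homomorphisms with mutually orthogonal ranges
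\[
\iota_i:M_{T_i}\otimes A_{V_i}\to A,\qquad\iota_i(e_{t,t'}\otimes b)=v_{i,t}\,b\,v_{i,t'}^*,
\]
where $M_{T_i}$ is the algebra of matrices indexed by $T_i$. They satisfy $\iota_i(e_{t,t}\otimes f)=t\cdot f$ for $f\in C_0(V_i)$.

\begin{lemma}\label{lem:divide}
Let $V$ be open, $C\subset V$ compact, $n\geq1$ and $\epsilon>0$. There is a c.p.c.\ order zero map $\psi:M_n\to A_V$ with $\psi(1)\in C_0(V)$ and $\capa(C\cap\{\psi(1)\neq1\})<\epsilon$.
\end{lemma}

\begin{proof}
Take a trivializing castle with remainder of capacity less than $\epsilon/2$, and with levels so small that those which meet $C$ lie in $V$. Using a large set $K$ in Theorem~\ref{thm:KS}, we can also arrange that $|T_i|>2n/\epsilon$. Choose $C_i$ by Lemma~\ref{lem:subdiv}(1), and $\chi_i\in C_0(V_i)$ with $1_{C_i}\leq\chi_i\leq1$.

Let $T_i'\subset\{t\in T_i\mid tV_i\cap C\neq\emptyset\}$ be obtained by discarding fewer than $n$ elements, so that $n$ divides $|T_i'|$. Let $\sigma_i:M_n\to M_{T_i}$ be a $^*$-homomorphism with $\sigma_i(1)=\sum_{t\in T_i'}e_{t,t}$. Put $\psi(x)=\sum_i\iota_i(\sigma_i(x)\otimes\chi_i)$. Then $\psi(1)=\sum_i\sum_{t\in T_i'}t\cdot\chi_i\in C_0(V)$, so $\psi$ takes values in $A_V$. A point of $C$ at which $\psi(1)\neq1$ lies outside $\bigcup_iT_iC_i$ or in a discarded level. Each of these two sets has capacity less than $\epsilon/2$.
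\end{proof}

\begin{proposition}\label{prop:Z}
Suppose that $[O]\leq[U]$ in $W(A)$ whenever $O,U$ are open and $\mu(O)<\mu(U)$ for all $\mu\in M_G(X)$. Then $A$ is $\Zs$-stable.
\end{proposition}

\begin{proof}
Let $\mathcal F$, $\epsilon$, $n$ and $a$ be as in Theorem~\ref{thm:HO}. We may assume that $\mathcal F$ consists of contractions in $\bigcup_{s\in S}\E_s$ for a finite symmetric set $S\ni e$. By Lemma~\ref{lem:diag} there is a non-empty open set $U$ with $[U]\leq[a]$. By minimality there is $\delta>0$ with $3\delta<\mu(U)$ for all $\mu\in M_G(X)$.

Fix an integer $q>3/\epsilon$, and take a trivializing castle as in Theorem~\ref{thm:KS} for $K=S^q$ and $\delta$. For $\xi\in\mathcal F\cap\E_s$ and $t,st\in T_i$, consider the contraction
\[
\lambda_{i,t,\xi}=v_{i,st}^*\,\xi\,v_{i,t}\in C(X).
\]
Subdivide the bases by Lemma~\ref{lem:subdiv}(2), keeping the same sections, so that each $\lambda_{i,t,\xi}$ is within $\epsilon/3$ of a constant on $V_i$. Choose $C_i\subset V_i$ by Lemma~\ref{lem:subdiv}(1). Lemma~\ref{lem:divide} gives maps $\psi_i:M_n\to A_{V_i}$ with
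\[
\sum_i|T_i|\capa(C_i\cap\{\psi_i(1)\neq1\})<\delta.
\]
Let $\beta_i(t)=q^{-1}|\{1\leq k\leq q\mid S^kt\subset T_i\}|$. Then $\beta_i=1$ on $T_i^K$, $\beta_i=0$ off $T_i^S$, and $|\beta_i(st)-\beta_i(t)|\leq1/q$ for $s\in S$. Define a c.p.c.\ order zero map by
\[
\varphi(x)=\sum_i\iota_i\Big(\sum_{t\in T_i}\beta_i(t)e_{t,t}\otimes\psi_i(x)\Big).
\]

The function $\varphi(1)=\sum_{i,t}\beta_i(t)\,(t\cdot\psi_i(1))$ equals $1$ on $\bigcup_iT_i^K(C_i\cap\{\psi_i(1)=1\})$. So the open support of $1-\varphi(1)$ has capacity less than $3\delta$, and by hypothesis $[1-\varphi(1)]\leq[U]\leq[a]$.

Let $\xi\in\mathcal F\cap\E_s$ and let $x\in M_n$ be a contraction. For $b\in A_{V_i}$ and $t,st\in T_i$ we have
\[
\xi v_{i,t}b=v_{i,st}\lambda_{i,t,\xi}b,\qquad bv_{i,st}^*\xi=b\lambda_{i,t,\xi}v_{i,t}^*.
\]
Since $\beta_i$ vanishes off $T_i^S$, it follows that
\[
\xi\varphi(x)-\varphi(x)\xi=\sum_i\iota_i\Big(\sum_{t\in T_i\cap s^{-1}T_i}e_{st,t}\otimes b_{i,t}\Big),
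\]
where $b_{i,t}=\beta_i(t)\lambda_{i,t,\xi}\psi_i(x)-\beta_i(st)\psi_i(x)\lambda_{i,t,\xi}$. These matrices have at most one non-zero entry in each row and column. The commutator therefore has norm at most $\max_{i,t}\|b_{i,t}\|\leq1/q+2\epsilon/3<\epsilon$, and Theorem~\ref{thm:HO} applies.
\end{proof}

Theorem~\ref{thm:comp} and Proposition~\ref{prop:Z} together give the following result, which contains Theorem~A.

\begin{theorem}\label{thm:main}
Let a countable amenable group $G$ act freely and minimally on a compact metric space $X$. Suppose that some infinite, finitely generated subgroup of $G$ acts with the small boundary property. Then $C(X)\rtimes_\V G$ is $\Zs$-stable for every twist $\V$.
\end{theorem}

\begin{corollary}
The $\mathrm C^*$-algebras in Theorem~\ref{thm:main} have nuclear dimension at most one. Two of them are isomorphic if and only if their Elliott invariants are isomorphic.
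\end{corollary}

\begin{proof}
They are simple, separable, unital, nuclear and $\Zs$-stable, and they satisfy the UCT. Apply \cite{CETWW} and the classification theorem \cite{CGSTW}.
\end{proof}

\section{Infinitely generated groups}\label{sec:inf}

\subsection{A Borsuk--Ulam lemma}
Let $Q$ be a finite $2$-group, $Z$ a finite $Q$-CW complex, and $W$ a finite-dimensional unitary representation of $Q$ with one-point compactification $S^W$. The equivariant stable cohomotopy group $\pi_Q^W(Z)$ consists of the classes of based $Q$-maps $Z_+\wedge S^R\to S^{W\oplus R}$, in the colimit over finite-dimensional representations $R$. The \emph{Euler class} is represented by the map $Z_+\to S^W$ sending $Z$ to $0$.

Call $(Q,Z,W)$ \emph{essential} if the Euler class is not divisible by $2$. In that case every continuous equivariant map $\zeta:Z\to W$ has a zero, since otherwise $r\zeta$, $0\leq r\leq\infty$, would be a null-homotopy of the Euler class.

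We use the Segal conjecture, proved by Carlsson \cite{Car}, in the form given in \cite{AHJM}. Let $I$ be the augmentation ideal of the Burnside ring $A(Q)$, and let $E_k$ be the $k$-skeleton of a model of $EQ$ with finite skeleta. Then the projections $Z\times E_k\to Z$ induce an isomorphism of pro-groups
\[
\big\{\pi_Q^W(Z)/I^r\pi_Q^W(Z)\big\}_r\longrightarrow\big\{\pi_Q^W(Z\times E_k)/I^r\pi_Q^W(Z\times E_k)\big\}_{k,r}.
\]
For a $2$-group, $A(Q)/2$ is a finite local ring, so $I^r\subset2A(Q)$ for large $r$. Tensoring the isomorphism with $\mathbb Z/2$ thus makes its source constant, and it follows that
\begin{equation}\label{eq:segal}
\pi_Q^W(Z)/2\to\pi_Q^W(Z\times E_k)/2\quad\text{is injective for some }k.
\end{equation}

\begin{lemma}\label{lem:BU}
Let $Q'\to Q$ be a surjection of finite $2$-groups with kernel $M$, and let $W$ be a finite-dimensional unitary representation of $Q'$. Suppose that $(Q,Z,W^M)$ is essential. Then there is $k$ such that $(Q',Z\times\Sigma,W)$ is essential for every $k$-connected finite $Q'$-CW complex $\Sigma$.
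\end{lemma}

\begin{proof}
Since $M$ acts trivially on $Z$, restricting maps to $M$-fixed points defines a homomorphism $\pi_{Q'}^W(Z)\to\pi_Q^{W^M}(Z)$. It preserves Euler classes, so $(Q',Z,W)$ is essential. By \eqref{eq:segal} for $Q'$, so is $(Q',Z\times E_k,W)$ for some $k$. As $E_k$ is a free $Q'$-complex of dimension at most $k$, it maps equivariantly to $\Sigma$. The induced map $Z\times E_k\to Z\times\Sigma$ pulls the Euler class back to the Euler class.
\end{proof}

\subsection{The counterexamples}

\begin{theorem}\label{thm:counter}
Let $G$ be a countable group with a central free abelian subgroup $N$, possibly trivial, such that $G/N$ is infinite and locally finite. Then there are a free, minimal, uniquely ergodic action of $G$ on a compact metric space $X$ and a twist $\V$ such that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $C(X)\rtimes_\V G$ has infinite radius of comparison, and
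\item the untwisted crossed product $C(X)\rtimes G$ is $\Zs$-stable.
\end{enumerate}
\end{theorem}

\begin{proof}
The group $G$ is amenable. Reducing the coordinates of $N$ modulo powers of $2$, we obtain characters $\omega_1,\omega_2,\dots$ of $N$, each of order a power of $2$, such that every $\nu\in N\setminus\{e\}$ has $\omega_m(\nu)\neq\pm1$ for some $m$. Put $N_0=N$ and $N_n=\bigcap_{m\leq n}\ker\omega_m$.

\emph{The building blocks.} We will choose subgroups $N=G_0\subsetneq G_1\subsetneq\cdots$ with union $G$ and with $G_n/N$ finite, together with integers $k_n\geq1$. Given these, write $G_n=\bigsqcup_{t\in R_n}G_{n-1}t$ with $e\in R_n$. The products $\mathbf t=t_1\cdots t_n$ with $t_m\in R_m$ form a transversal $D_n$ for $N$ in $G_n$. Let $|\mathbf t|$ be the largest $m$ with $t_m\neq e$, and let $|e|=0$. Set
\[
Z_n=\prod_{m=1}^nS(\mathbb C^{k_m}),\qquad\mathcal U_n=\prod_{m=1}^nU(k_m),\qquad Q_n=\{\pm1\}^n\times N/N_n,
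\]
where $S(\mathbb C^k)$ is the unit sphere. The $2$-group $Q_n$ acts on $Z_n$ by $(\varepsilon,\nu)z=(\varepsilon_m\omega_m(\nu)z_m)_m$. This commutes with the transitive action of $\mathcal U_n$. Define characters of $\{\pm1\}^n$ and a representation of $Q_n$ by
\[
\sigma_{\mathbf t}(\varepsilon)=\prod_{m:\,t_m\neq e}\varepsilon_m,\qquad
W_n=\bigoplus_{\mathbf t\in D_n}\big(\sigma_{\mathbf t}\otimes\ell^2(N/N_n)\big)^{\oplus|\mathbf t|}.
\]
The subspace of $W_n$ fixed by the kernel of $Q_n\to Q_{n-1}$ is $W_{n-1}$.

Let $\widetilde X_n$ be the quotient of $G_n\times Z_n$ by the relation $(g\nu,z)\sim(g,\nu z)$ for $\nu\in N$, with $G_n$ acting on the left, and let $X_n=\widetilde X_n/\{\pm1\}^n$. We write $[g,z]$ for points of either space. Thus $X_n$ is a disjoint union of \emph{sheets}, which are copies of $Z_n/\{\pm1\}^n$ indexed by $D_n$. The group $G_n$ acts through the finite group $G_n/N_n$ and permutes the sheets transitively. Let $\mu_n$ be the $G_n$-invariant probability measure which gives the sheets equal mass and is $\mathcal U_n$-invariant on each of them.

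We will also choose $u_{n,t}\in\mathcal U_{n-1}$ for $t\in R_n$. Since $N$ is central, the formula
\[
p_n[gt,z]=[g,\,u_{n,t}(z_1,\dots,z_{n-1})],\qquad g\in G_{n-1},\ t\in R_n,
\]
defines $G_{n-1}$-equivariant surjections $\widetilde X_n\to\widetilde X_{n-1}$ and $X_n\to X_{n-1}$. The latter sends $\mu_n$ to $\mu_{n-1}$. We use it to regard $C(X_{n-1})$ as a subalgebra of $C(X_n)$.

\emph{The choices.} The triple $(Q_0,Z_0,W_0)$ is essential, as its Euler class is $1\in\mathbb Z$. Suppose that stage $n-1$ has been built, that $(Q_{n-1},Z_{n-1},W_{n-1})$ is essential, and that dense sequences $(f_{m,j})_j$ in $C(X_m)$ have been fixed for $m<n$.

For $f\in C(X_{n-1})$, the average of $f$ over the $G_n$-orbit of $[e,z]\in X_n$ will be the average of
\[
f[\mathbf t,\,u_{n,t}\,\nu(z_1,\dots,z_{n-1})]\quad\text{over }\mathbf t\in D_{n-1},\ \nu\in N/N_n,\ t\in R_n.
\]
This tends to $\mu_{n-1}(f)$, uniformly in $z$, as the empirical distribution of the $u_{n,t}$ tends to Haar measure. Since $G/N$ is infinite and locally finite, $|R_n|$ can be made arbitrarily large. We can therefore choose $G_n$, containing the $n$th element in a fixed enumeration of $G$, and the $u_{n,t}$, so that
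\begin{equation}\label{eq:equi}
\text{all $G_n$-orbit averages of $f_{m,j}$ are within $1/n$ of $\mu_m(f_{m,j})$, for $m,j<n$.}
\end{equation}
These choices do not involve $k_n$, and they determine $W_n$. By Lemma~\ref{lem:BU}, we can then take $k_n$ so large that $(Q_n,Z_n,W_n)$ is essential.

\emph{The action.} Let $X=\varprojlim X_n$, on which $G=\bigcup_nG_n$ acts. An element of $G_n\setminus N$ moves every sheet of $X_n$. An element $\nu\in N$ with $\omega_n(\nu)\neq\pm1$ has no fixed point in $X_n$. So the action is free. By \eqref{eq:equi}, the only invariant probability measure is $\mu=\varprojlim\mu_n$. It has full support, and every non-empty closed invariant set carries an invariant measure. So the action is minimal.

\emph{The twist.} Let $\mathscr L_n$ be the Hermitian line bundle over $X_n$ which, on the sheet $\mathbf t$, is associated to the principal $\{\pm1\}^n$-bundle $\widetilde X_n\to X_n$ by the character $\sigma_{\mathbf t}$. Its sections over that sheet are the continuous functions $\zeta:Z_n\to\mathbb C$ with $\zeta(\varepsilon z)=\sigma_{\mathbf t}(\varepsilon)\zeta(z)$. We have
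\[
\mathscr L_n=p_n^*\mathscr L_{n-1}\otimes\mathscr K_n,
\]
where $\mathscr K_n$ is associated to the trivial character on the sheets with $t_n=e$, and to $\varepsilon_n$ on the others. Both of these unions of sheets are $G_{n-1}$-invariant, so $G_{n-1}$ acts unitarily on $\mathscr K_n$.

The bundles $\V^n_g(x)=\Hom(\mathscr L_n(x),\mathscr L_n(gx))$, multiplied by composition, form a twist for the action of $G_n$ on $X_n$. For $g\in G_{n-1}$, tensoring with the action of $g$ on $\mathscr K_n$ identifies $p_n^*\V_g^{n-1}$ with $\V_g^n$, compatibly with multiplication. Pulling back to $X$, we obtain a twist $\V$ for $G$. The algebras $A_n=C(X_n)\rtimes_{\V^n}G_n$ embed in $A=C(X)\rtimes_\V G$, because the natural maps respect the faithful expectations. Their union is dense.

\emph{Proof of \textup{(1)}.} Let $q_m\in C(X_m)$ be the indicator function of the union of the sheets with $t_m\neq e$. Every tracial state of $A$ restricts to $\mu$, and so takes the value $1-1/|R_m|\geq1/2$ at $q_m$. It therefore suffices to show that $[1]\not\leq m[q_m]$ for every $m$.

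Suppose otherwise. Then there are $a_1,\dots,a_m\in q_mA$ with $\|1-\sum_ia_i^*a_i\|<1$. By density we may assume that, for some $n\geq m$, each $a_i$ is a finite sum of sections of the bundles $\V_g^n$, $g\in G_n$. Such a section $\xi$ acts on the continuous sections of $\mathscr L_n$ by $(\xi\zeta)(gx)=\xi(x)\zeta(x)$. For each orbit $G_nx\subset X_n$, the same formula defines a $^*$-representation of $A_n$ on $\bigoplus_{y\in G_nx}\mathscr L_n(y)$. In this representation the $a_i$ have no common kernel.

The bundle $\mathscr L_n$ is trivial on the sheet $e$. Let $\zeta$ be the section equal to $1$ there and to $0$ elsewhere. Every orbit meets that sheet, so there is no orbit on which $a_1\zeta,\dots,a_m\zeta$ all vanish identically. Let $\zeta_{i,\mathbf t}:Z_n\to\mathbb C$ be the restriction of $a_i\zeta$ to the sheet $\mathbf t$. It is zero unless $t_m\neq e$, in which case $|\mathbf t|\geq m$. The orbit of $[e,z]$ consists of the points $[\mathbf t,\nu z]$. Hence
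\[
z\mapsto\big(\zeta_{i,\mathbf t}(\nu^{-1}z)\big)_{i,\mathbf t,\nu}\in\bigoplus_{\mathbf t:\,t_m\neq e}\big(\sigma_{\mathbf t}\otimes\ell^2(N/N_n)\big)^{\oplus m}\subset W_n
\]
is a $Q_n$-equivariant map on $Z_n$ without zeros. This contradicts the fact that $(Q_n,Z_n,W_n)$ is essential.

\emph{Proof of \textup{(2)}.} The action has the SBP, so it suffices to check the hypothesis of Proposition~\ref{prop:Z} for the trivial twist. Let $O,U$ be open with $\mu(O)<\mu(U)$, and let $O'$ be open with closure in $O$. For large $n$ there are $c_0,w_0\in C(X_n)_+$ with $c_0>1$ on $O'$, $w_0\leq1_U$ and $\mu(c_0)<\mu(w_0)$. By \eqref{eq:equi} we may increase $n$ so that $w_0-c_0$ has positive sum over every $G_n$-orbit in $X_n$. Let $g_1,\dots,g_r$ represent $G_n/N_n$, and define
\[
b_l=\min\{c_{l-1},\,g_l^{-1}\cdot w_{l-1}\},\qquad c_l=c_{l-1}-b_l,\qquad w_l=w_{l-1}-g_l\cdot b_l.
\]
On each orbit one of $c_r,w_r$ vanishes identically, while the sum of $w_l-c_l$ does not depend on $l$. So $c_r=0$. Since $b_l\leq1$, the open sets $O_l=\{b_l>0\}\cap\{c_l>0\}$ cover $O'$: for $x\in O'$, take the first $l$ with $b_l(x)>0$. On $g_lO_l$ we have $w_{l-1}>0=w_l$, so the sets $g_lO_l$ are disjoint subsets of $U$. For the trivial twist, Lemma~\ref{lem:move} gives
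\[
[O']\leq\sum_l[O_l]=\sum_l[g_lO_l]\leq[U].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem B]
Theorem~A shows that (1) implies (2). Next, (2) implies (3), because uniquely ergodic actions have the SBP and $\Zs$-stability forces the radius of comparison to vanish.

Suppose that $G$ is abelian and not finitely generated. Let $\mathcal B$ be a maximal $\mathbb Z$-linearly independent subset of $G$, and let $N$ be the free abelian subgroup generated by $\{2b\mid b\in\mathcal B\}$. Then $G/N$ is a torsion abelian group, so it is locally finite. If it were finite, then $\mathcal B$ would be finite and $G$ would be finitely generated. Thus Theorem~\ref{thm:counter} applies, and (3) fails. For an infinite locally finite group, apply Theorem~\ref{thm:counter} with $N=\{e\}$.
\end{proof}

\end{document}
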